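\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Cas}{\mathsf{C}}
\newcommand{\sw}{\mathsf{s}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rm}{\mathrm{Rm}}

\begin{document}
\title{Large deformations of complete quaternionic-K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete quaternionic-K\"ahler manifold of dimension at least $8$ follows every real-analytic deformation of its conformal infinity, however large. In particular, every quaternionic-contact structure on the sphere that is joined to the standard one by an analytic path bounds a complete quaternionic-K\"ahler metric on the ball.
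\end{abstract}

\maketitle

\section{Introduction}

A complete Einstein metric asymptotic to a hyperbolic space induces a geometric structure on its boundary at infinity, and one wants to know which structures arise. For the complex model, Cheng and Yau \cite{CY80} construct such a metric on every bounded strictly pseudoconvex domain. For the real model, Graham and Lee \cite{GL91} fill the conformal structures close to the round one. To go further by a continuity method one must prevent the interior from degenerating, and this has been done only under additional hypotheses, see \cite{And08,CG25}.

This paper concerns the quaternionic model, the metric
$$g_{\mathbb H}=\frac{4\,euc}{\rho}+\frac{1}{\rho^2}\Big(d\rho^2+\sum_{i=1}^3(I_id\rho)^2\Big),\qquad \rho=1-|x|^2,$$
on the unit ball of $\mathbb H^{n+1}$, $n\geq1$. The corresponding boundary geometry was introduced by Biquard.

\begin{defi}[\cite{Biq00}]
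A quaternionic-contact (QC) structure on $M^{4n+3}$ is a distribution $H$ which is locally the kernel of three 1-forms $\eta_i$ with $d\eta_i|_H=g_H(I_i\cdot,\cdot)$, for a metric $g_H$ and a quaternionic triple $(I_1,I_2,I_3)$ on $H$.
\end{defi}

When $n=1$ we always assume that $H$ is integrable in the sense of Duchemin \cite{Duc04}, a condition that is necessary for what follows.

For real-analytic $H$ the local problem is solved. By \cite{Biq00,Duc04}, a collar of $M$ carries a unique germ of quaternionic-K\"ahler metric
\begin{equation}\label{asym}
g\sim\frac{1}{\rho^2}(d\rho^2+\eta_1^2+\eta_2^2+\eta_3^2)+\frac1\rho\, g_H
\end{equation}
with $\rho^2g$ analytic up to the boundary. Duchemin \cite{Duc06} showed that its quaternionic structure extends across $M$, which thus becomes a hypersurface of a quaternionic manifold. The global problem is whether the collar can be closed up on the inside.

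\begin{defi}
A \emph{filling} of a closed real-analytic QC manifold $(M,H)$ is a complete connected quaternionic-K\"ahler manifold which coincides with this collar outside a compact set.
\end{defi}

LeBrun \cite{LeB91} constructed an infinite-dimensional family of complete deformations of $g_{\mathbb H}$. Biquard \cite{Biq02} then proved that every QC structure close enough to the standard one on the sphere is the conformal infinity of a complete quaternionic-K\"ahler metric on the ball; see also \cite{Duc04} for $n=1$. His proof uses a circle action on the twistor space of the model and is confined to small deformations. Our result has no smallness assumption, and it applies to fillings of any topology.

\begin{thm}\label{main}
Let $M$ be a closed manifold of dimension $4n+3\geq7$, and let $(H_t)_{t\in[0,1]}$ be a family of QC structures on $M$, real-analytic in the point and in $t$. If $(M,H_0)$ has a filling $N$, then every $(M,H_t)$ has a filling diffeomorphic to $N$.
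\end{thm}

\begin{cor}
Every real-analytic QC structure on $S^{4n+3}$ that is joined to the standard one by a piecewise analytic path of such structures is the conformal infinity of a complete quaternionic-K\"ahler metric on the ball.
\end{cor}

The hypothesis on $H_0$ cannot be dropped. A filling of a compact quotient of the quaternionic Heisenberg group would be a convex cocompact hyperbolic manifold whose group contains parabolic elements, so none exists.

The theorem is special to quaternionic geometry in dimension at least $8$. In dimension $4$ it fails even for small deformations \cite{Biq02}. In the complex case the interior can degenerate while the boundary stays regular: the domains $\{\sum z_i^2=t,\ |z|<1\}$ acquire a singular point at $t=0$, although their boundaries form an analytic family of strictly pseudoconvex CR manifolds.

We use a continuity method. As in the work of Hodgson and Kerckhoff on hyperbolic cone-manifolds \cite{HK05}, we bound the infinitesimal deformation in terms of boundary data and integrate along the path. The main point is that the variation of the metric has a potential, the variation of the $Sp(1)$-connection, whose equation does not contain the Weyl curvature. We bound this potential on unit balls, which rules out collapse. We then show that, modulo gauge transformations, it is of size $O(r)$ on balls of radius $r$, which rules out curvature blow-up.

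Section 2 writes the quaternionic-K\"ahler condition as an equation on a connection and proves the Weitzenb\"ock formulas we need. Section 3 uses Duchemin's extension across $M$ to obtain a vanishing theorem with compact supports. Section 4 deduces that a filling can be continued for a short time. The a priori estimates are in Section 5, and Theorem \ref{main} is proved in Section 6.

\section{Quaternionic-K\"ahler metrics as connections}

From now on $m=n+1\geq2$. A quaternionic-K\"ahler manifold $(N^{4m},g,\Q)$ is normalized by $\mathrm{Ric}=-(m+2)\kappa g$, with $\kappa=1$ unless the metric has been rescaled. For background see \cite[Ch.~14]{Bes87}.

\subsection{The equation}

Let $(I_1,I_2,I_3)$ be a local quaternionic basis of $\Q$ and $\omega_i=g(I_i\cdot,\cdot)$. The curvature is
\begin{equation}\label{curv}
R(X,Y)=\frac\kappa2\sum_i\omega_i(X,Y)I_i+R'(X,Y),
\end{equation}
where $R'$ is a section of $\mathrm{Sym}^2\mathfrak{sp}(m)$. Declare the basis $\varepsilon_i=I_i/2$ orthonormal, so that the bracket of $\Q$ is the cross product. The connection $A$ induced on $\Q$ then has curvature $F=\kappa\sum\omega_i\otimes\varepsilon_i$.

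For an oriented Euclidean bundle $\Q$ of rank $3$, let $\Orb\subset\Lambda^2\otimes\Q$ consist of the elements $\sum\omega_i\otimes\varepsilon_i$ such that $(\omega_i)$ are the K\"ahler forms of some quaternionic Hermitian structure on the tangent space. The fibres of $\Orb$ are orbits $GL(4m,\mathbb R)/Sp(m)$. The following lemma is an analogue of the four-dimensional formulation in \cite{Fin11}.

\begin{lm}\label{conn}
A connection $A$ on $\Q$ whose curvature lies in $\Orb$ is the connection induced by a quaternionic-K\"ahler metric with $\kappa=1$.
\end{lm}

\begin{proof}
By the Bianchi identity, $\sum\omega_i^2$ is closed and the $\omega_i$ generate a differential ideal. Hence the structure is quaternionic-K\"ahler \cite{Swa91}. The difference $\sum a_i\otimes\varepsilon_i$ between $A$ and the induced connection satisfies $a_j\wedge\omega_k=a_k\wedge\omega_j$. Wedging with $a_j$ gives $a_j\wedge a_k=0$. Since every nonzero combination of the $\omega_i$ is nondegenerate, the $a_i$ vanish.
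\end{proof}

\subsection{Salamon's complex}

Let $S^l$ be the irreducible representation of $Sp(1)$ of highest weight $l$, and write $T^*N\otimes\mathbb C=E\otimes S^1$. Let $\A^q\subset\Lambda^q\otimes\Q$ be the component of highest weight; its complexification is $\Lambda^qE\otimes S^{q+2}$. If $\pi$ is the projection onto $\A^q$, the operators $D=\pi d_A$ form an elliptic complex
$$\Q=\A^0\xrightarrow{D}\A^1\xrightarrow{D}\A^2\xrightarrow{D}\A^3\to\cdots,$$
see \cite{Sal86}. The adjoint $D^*$ is the restriction of the codifferential $\delta$.

The tangent space to $\Orb$ at $F$ is a quotient of $\mathfrak{gl}(4m,\mathbb R)$, so it does not contain $S^4$. Its codimension is $5m(2m-1)$, the rank of $\A^2$. It is therefore the kernel of $\pi$.

Every $\Q$-valued 1-form is uniquely written $a=\pi a+\iota_XF$. Infinitesimal automorphisms of $\Q$, covering vector fields $X$, change $A$ by $d_A\sigma+\iota_XF$. Thus $\pi d_Aa=D\pi a$, and the linearized equation is
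$$D\pi a=0.$$
A solution $a$ changes the metric by a tensor $h(a)$, which is a parallel linear function of $\nabla a$. We have $h(d_A\sigma)=0$ and $h(\iota_XF)=\mathcal L_Xg$. In particular, $h(D\sigma)$ is a Lie derivative of $g$.

\subsection{Weitzenb\"ock formulas}

Formulas of the following kind underlie the vanishing theorems of Horan \cite{Hor96}, Nagatomo and Nitta \cite{NN97}, and Homma \cite{Hom06} on compact manifolds. We derive them because the exact constants matter. For a 1-form $\beta$, let $\sw$ exchange the two tangent indices of $\nabla\beta$.

\begin{prop}\label{weitz}
Let $q\leq2$ and $\kappa\geq0$, and let $\beta$ be a section of $\A^q$, compactly supported in (i) and (ii).
\begin{itemize}
\item[(i)] $\|\nabla\beta\|^2\geq m(q+4)\kappa\|\beta\|^2$. If $q=0$, then $D^*D=\frac23(\nabla^*\nabla+2m\kappa)$.
\item[(ii)] $\|D\beta\|^2+\|D^*\beta\|^2\geq(4m-3q)\kappa\|\beta\|^2$.
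\item[(iii)] If $q=1$, then $\nabla^*\nabla\beta+(m-4)\kappa\beta$ is a parallel linear function of $\nabla D\beta$ and $\nabla D^*\beta$.
\item[(iv)] If $q=1$ and $D\beta=0$, then $\langle\nabla\beta,\sw\nabla\beta\rangle\geq-\frac13|\nabla\beta|^2$ at every point.
\end{itemize}
\end{prop}

\begin{proof}
Put $l=q+2$. Let $J_i$ be the action of $I_i$ on an associated bundle, and let $\Cas=\sum J_i\otimes J_i$ on a tensor product. On $S^1\otimes S^l=S^{l+1}\oplus S^{l-1}$ the eigenvalues of $\Cas$ are $-l$ and $l+2$. Split $T=\nabla\beta=T^++T^-$ accordingly.

By \eqref{curv}, $\sum_a\nabla^2_{e_a,I_ie_a}=m\kappa J_i$ for an orthonormal frame $(e_a)$. Also $\sum J_i^2=-l(l+2)$. Integrating $\langle T,\Cas T\rangle$ by parts gives
\begin{equation}\label{H}
l\|T^+\|^2-(l+2)\|T^-\|^2=ml(l+2)\kappa\|\beta\|^2.
\end{equation}
This proves (i), and also (ii) for $q=0$, where $D\beta=T^+$.

Let $q\geq1$. Let $\sw$ be the sum of the $q$ transpositions of the derivative index with a form index, and let $\tau$ be the same sum acting on the factors $E$ only. On $E\otimes\Lambda^qE$, the operator $\tau$ is $-q$ on $\Lambda^{q+1}E$ and $1$ on its complement. On $S^1\otimes S^l$, the sum of the $l$ transpositions of the first factor with one of the others is $(l-\Cas)/2$. By symmetry each of them has quadratic form $1$ on $S^{l+1}$ and $-1/l$ on $S^{l-1}$. Hence
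\begin{equation}\label{flip}
\langle T,\sw T\rangle=\langle T^+,\tau T^+\rangle-\tfrac1l\langle T^-,\tau T^-\rangle .
\end{equation}
Since $|d_A\beta|^2=|T|^2-\langle T,\sw T\rangle$, we get
\begin{equation}\label{Dbeta}
|D\beta|^2=\langle T^+,(1-\tau)T^+\rangle,\qquad |d_A\beta|^2\leq|D\beta|^2+(1+\tfrac1l)|T^-|^2 .
\end{equation}
If $q=1$ and $D\beta=0$, then $\tau T^+=T^+$, and (iv) follows from \eqref{flip}.

Consider the curvature term in the Weitzenb\"ock formula for $d_A\delta+\delta d_A$ on $\A^q$. The Ricci tensor contributes $-q(m+2)\kappa$, and the curvature of $\Q$ contributes $\frac\kappa2\Cas=-q\kappa$. For $q=2$ there is also $-2$ times the curvature operator, which is nonnegative on $\Lambda^2E\otimes S^2$ by \eqref{curv}. With \eqref{Dbeta} this gives
$$\|D\beta\|^2+\|D^*\beta\|^2\geq\|T^+\|^2-\tfrac1l\|T^-\|^2-q(m+3)\kappa\|\beta\|^2.$$
Now (ii) follows from \eqref{H}.

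For (iii), let $q=1$. A compactly supported 1-form $\gamma$ with values in a tensor power of $\Q$ satisfies
$$\int\langle\nabla\gamma,\sw\nabla\gamma\rangle=\|\delta\gamma\|^2+\kappa\int\Big((m+2)|\gamma|^2-\tfrac12\langle\Cas\gamma,\gamma\rangle\Big).$$
For $\gamma=\beta$ we have $\Cas=-2$, so
\begin{equation}\label{F1}
\int\langle T,\sw T\rangle=\|\delta\beta\|^2+(m+3)\kappa\|\beta\|^2.
\end{equation}
Next take $\gamma=\sum(\beta\circ I_i)\otimes\varepsilon_i$, so that $|\gamma|^2=3|\beta|^2$. The new factor $\Q$ contributes $4|\gamma|^2$ to $\langle\Cas\gamma,\gamma\rangle$. The old one contributes $2|\beta|^2$, because $\sum_iI_i^{-1}I_jI_i=-I_j$. Moreover,
$$\langle\nabla\gamma,\sw\nabla\gamma\rangle=-\sum_{i,a,b}\langle T(e_a,e_b),T(I_ie_b,I_ie_a)\rangle=\langle T,(2\tau-\sw)T\rangle .$$
Therefore
\begin{equation}\label{F2}
\int\langle T,(2\tau-\sw)T\rangle=\|\delta\gamma\|^2+(3m-1)\kappa\|\beta\|^2.
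\end{equation}
Add $\frac78$ of \eqref{F1} to $\frac18$ of \eqref{F2}. By \eqref{flip} the terms in $T^-$ cancel, and \eqref{Dbeta} gives
$$\|T^+\|^2=\tfrac54(m+2)\kappa\|\beta\|^2+\|D\beta\|^2+\tfrac78\|\delta\beta\|^2+\tfrac18\|\delta\gamma\|^2.$$
By \eqref{H}, $\|T\|^2=\frac85\|T^+\|^2-3m\kappa\|\beta\|^2$. So $\|T\|^2+(m-4)\kappa\|\beta\|^2$ is a combination of the last three terms.

Finally, $\delta\gamma$ depends only on the contraction of the two factors $E$ in $T$. This contraction lies in $S^4\oplus S^2$, and its components are determined by $D\beta$ and $D^*\beta$. Polarizing the identity gives (iii).
\end{proof}

On a complete manifold, compactly supported sections are dense for the graph norm of $D+D^*$. The usual Hilbert space argument then gives the following.

\begin{cor}\label{L2}
Let $N$ be complete, with $\kappa=1$.
\begin{itemize}
\item[(i)] Every $D$-closed $L^2$ section of $\A^2$ is $D\alpha$ for some $\alpha\in L^2$.
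\item[(ii)] If $\alpha$ is a section of $\A^1$ with $\alpha,D\alpha\in L^2$, then $\alpha=\beta+D\sigma$ with $\sigma,\nabla\sigma\in L^2$, $D^*\beta=0$ and $\|\beta\|\leq\|D\alpha\|$.
\end{itemize}
\end{cor}

\section{Fillings and twistor spaces}

\subsection{The collar}

We recall the local theory in the form that we use.

\begin{thm}[\cite{Biq00,Duc04,Duc06}]\label{collar}
Let $(M,H)$ be a closed real-analytic QC manifold. For some $\epsilon>0$, the manifold $M\times(-\epsilon,\epsilon)$, with second coordinate $\rho$, has an analytic quaternionic structure with the following properties.
\begin{itemize}
\item[(i)] On $\{\rho>0\}$ it underlies a quaternionic-K\"ahler metric $g$ satisfying \eqref{asym}, and $\rho^2g$ extends analytically across $M$.
\item[(ii)] Its twistor space has a holomorphic 1-form $\theta$, with values in a line bundle $L$, which over $\{\rho>0\}$ is the contact form of $g$.
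\item[(iii)] The boundary of the part $\{\rho>0\}$ of the twistor space has a Levi form with $2m-1$ positive eigenvalues and one negative eigenvalue.
\end{itemize}
\end{thm}

The construction complexifies the twistor CR manifold of $H$ and applies Kodaira's deformation theorem to its rational curves. For an analytic family $H_t$, both steps can be carried out on the total space of the family. The normal bundle of the curves gains a trivial summand, so Kodaira's theorem still applies. Thus, locally in $t$, all the data of Theorem \ref{collar} depend analytically on $t$.

It suffices to prove Theorem \ref{main} on a compact interval where this holds, starting from any of its points and moving in either direction. We may therefore assume that it holds on $[0,1]$. We identify the bundles $\Q$ for different $t$, and denote by $\bar A_t$ the resulting analytic family of connections on the collar.

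Under the Heisenberg dilations at a boundary point, the collar metric converges smoothly to the hyperbolic metric, and the level sets of $\rho$ converge to horospheres. So we can fix $c>0$ such that, uniformly in $t$:
\begin{itemize}
\item the collar has bounded geometry on $\{0<\rho\leq2c\}$;
\item the hypersurface $\Sigma=\{\rho=c\}$ is strictly convex as the boundary of $\{\rho\geq c\}$;
\item the Levi condition (iii) holds on all the levels $|\rho|\leq2c$.
\end{itemize}
From now on a filling is required to have the form
$$N=\Omega\cup_\Sigma\big(M\times(0,c]\big),$$
with $\Omega$ compact. The given filling of $H_0$ has this form if $c$ is small. Since Einstein metrics are analytic, the identification with the collar extends slightly across $\Sigma$.

\subsection{Cohomology with compact supports}

\begin{prop}\label{compact}
Let $N$ be a filling.
\begin{itemize}
\item[(i)] A smooth $D$-closed section $\beta$ of $\A^2$ with compact support in the interior of $\Omega$ is $D\alpha$, with $\alpha$ smooth and compactly supported in the interior of $\Omega$.
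\item[(ii)] A $D$-closed $L^2$ section of $\A^1$ supported in $\Omega$ is $D\sigma$, with $\sigma\in W^{1,2}_0(\Omega)$.
\end{itemize}
\end{prop}

\begin{proof}
Extend $N$ across $M$ by Theorem \ref{collar}. Let $Z$ be the twistor space of the extension, and for $|s|\leq c$ let $Z_s$ be the interior of the part lying over $\Omega\cup\{\rho\geq s\}$.

An element of $\Q_x$ defines a rotation field on the twistor line over $x$. Applying $\theta$ to it gives a section of $L$. Thus a section $\beta$ of $\A^q$ defines, by pull-back and projection, an $L$-valued $(0,q)$-form $\hat\beta$ on $Z_0$. This identifies $\A^q\otimes\mathbb C$ with the horizontal forms that are holomorphic along the twistor lines, and it identifies $D$ with $\bar\partial$ \cite{Sal86}.

Let $q\leq1$ and $\alpha\in L^2(\A^q)$. In terms of smooth metrics on $Z$ and $L$ we have $|\hat\alpha|\leq C\rho^{-1}|\alpha|_g$. The volume form of $g$ is comparable to $\rho^{-2m-2}$ times a smooth one. Hence $\hat\alpha/\rho$ is square integrable near $\rho=0$. Cutting off at $\rho\approx\epsilon$ and letting $\epsilon\to0$ shows that extension of $\hat\alpha$ by zero commutes with $\bar\partial$, provided $D\alpha$ vanishes near infinity.

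For (ii), Corollary \ref{L2} gives $\sigma$ with $\sigma,\nabla\sigma\in L^2(N)$. The extension of $\hat\sigma$ by zero is holomorphic on $\{|\rho|<c\}$ and vanishes for $\rho<0$. So $\sigma=0$ outside $\Omega$.

For (i), Corollary \ref{L2} and extension by zero show that $\hat\beta$ is $\bar\partial$ of a current with compact support in $Z_{-c}$. For large $\lambda$, the Levi form of $e^{-\lambda\rho}$ has at most one nonpositive eigenvalue on $\{|\rho|\leq2c\}$. By the Andreotti--Grauert theorem \cite{AG62}, \cite[\S12]{HL88}, for $p\geq2$ and any holomorphic vector bundle $U$ the groups $H^p(Z_s,U)$ are finite-dimensional, and the restriction maps between them are isomorphisms. As $\dim Z=2m+1$ and $2m-1\geq2$, Serre duality \cite{Ser55} gives
$$H^2_c(Z_s,L)=H^{2m-1}(Z_s,K_Z\otimes L^{-1})^*.$$
So $H^2_c(Z_c,L)\to H^2_c(Z_{-c},L)$ is injective, and $\hat\beta=\bar\partial u$ with $u$ smooth and compactly supported in $Z_c$.

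The bundle $L$ has degree $2$ on the twistor lines. Solving $\bar\partial$ on each line, we can therefore assume that $u$ is horizontal. Since $\bar\partial u$ is horizontal too, $u$ is holomorphic along the lines. Thus $u=\hat\alpha$, and we take the real part of $\alpha$.
\end{proof}

\section{Small deformations}

This section continues an arbitrary filling for a short time. The result is an analogue of Kiremidjian's extension theorem for CR structures \cite{Kir79}. To simplify the notation we start at $t=0$.

\begin{prop}\label{open}
Let $(N,A)$ be a filling of $H_0$. For every integer $k_0$ there is a family of connections $A_t$ on $N$, defined for small $|t|$ and of class $C^{k_0}$ in the point and in $t$, such that $A_0=A$, $F_{A_t}\in\Orb$, and $A_t=\bar A_t$ outside $\Omega$.
\end{prop}

Take $k_0=10$. By Lemma \ref{conn} and the regularity of Einstein metrics \cite{DK81}, each $A_t$ then defines a filling of $H_t$ diffeomorphic to $N$.

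\subsection{The formal solution}

Write $\bar A_t=A+\sum_{j\geq1}t^jb_j$. We construct a formal solution $A+\sum t^ja_j$ with $a_j$ smooth and equal to $b_j$ near $\{\rho\leq c\}$.

Suppose that $a_1,\dots,a_{j-1}$ have been found. Let $\chi$ be a cut-off function equal to $1$ near $\{\rho\leq c\}$ and supported where $b_j$ is defined. The connection $A(t)=A+\sum_{i<j}t^ia_i+t^j\chi b_j$ has curvature
$$\omega(t)+t^j\beta+O(t^{j+1}).$$
Here $\omega(t)$ is a section of $\Orb$, and $\beta$ is a section of $\A^2$ with compact support in the interior of $\Omega$.

Choose a linear connection preserving the $Sp(m)Sp(1)$-structure defined by $\omega(t)$. Then $d_{A(t)}\omega(t)$ is an equivariant linear function of its torsion and of its difference with $A(t)$ on $\Q$. These tensors have $Sp(1)$-weights at most $3$. So $d_{A(t)}\omega(t)$ has no component of weight $5$ for the structure $\omega(t)$. The Bianchi identity now gives $D\beta=0$. Write $\beta=D\alpha$ by Proposition \ref{compact}, and put $a_j=\chi b_j-\alpha$.

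\subsection{A boundary estimate}

Let $\|\cdot\|_k$ denote the $L^2$ Sobolev norms, with $k$ large. Let $\mathcal S$ be the space of 1-forms $a=\alpha+\iota_XF$ on $\Omega$, with $\alpha=\pi a$, such that
$$D^*\alpha=0,\qquad\nabla^*\nabla X=0.$$

\begin{lm}\label{bdry}
For $a\in\mathcal S$ one has $\|a\|_{k+1}\leq C\big(\|D\alpha\|_k+\|a|_{T\Sigma}\|_{k+1/2}\big)$.
\end{lm}

\begin{proof}
Let $P$ be the sum of $\|a\|_k$ and the two norms on the right. By Proposition \ref{weitz}(iii), $\|\nabla^*\nabla a\|_{k-1}\leq CP$. Choose a defining function $\phi$ of $\Sigma$ and a vector field $\xi$ with $d\phi(\xi)=1$ on $\Sigma$. Put $u=a(\xi)$ and $a'=a-d\phi\otimes u$.

The boundary value of $a'$ is determined by $a|_{T\Sigma}$, and $\|\nabla^*\nabla a'\|_{k-1}\leq CP$. The Dirichlet estimate gives $\|a'\|_{k+1}\leq CP$. Since $\pi d_Aa=D\alpha$, the restriction of $\pi(d_Au\wedge d\phi)$ to $\Sigma$ has $(k-\frac12)$-norm at most $CP$.

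The map $u\mapsto\pi(d_Au\wedge d\phi)$ is a differential operator on $\Sigma$, and its symbol is injective. Indeed, let $\zeta$ be a real covector independent of $d\phi$. At the point $I$ of the twistor line, the symbol is $\zeta^{0,1}\wedge d\phi^{0,1}\otimes\hat u(I)$, and for $u\neq0$ this vanishes for at most four values of $I$. Hence $\|u|_\Sigma\|_{k+1/2}\leq CP$. The Dirichlet estimate now gives $\|a\|_{k+1}\leq CP$.

By compactness, the term $\|a\|_k$ can be removed once we show that $D\alpha=0$ and $a|_{T\Sigma}=0$ imply $a=0$. In that case $a-d_A(\phi u)$ vanishes on $\Sigma$. So $\alpha-D(\phi u)$, extended by zero, is $D$-closed on $N$. By Proposition \ref{compact}(ii), $\alpha=D\sigma$ with $\sigma\in W^{1,2}_0(\Omega)$. As $D^*\alpha=0$, we get $\alpha=0$. Then $\iota_XF|_{T\Sigma}=0$, which forces $X=0$ on $\Sigma$, and hence on $\Omega$.
\end{proof}

\subsection{Proof of Proposition \ref{open}}

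Restrict the formal solution to $\Omega$. The time-$t^j$ flow of an infinitesimal automorphism $(\sigma,Y)$ changes $a_j$ by $d_A\sigma+\iota_YF$ and leaves the previous terms unchanged. By solving the Dirichlet problem first for $D^*D$ and then for $\nabla^*\nabla$, we choose $(\sigma,Y)$ vanishing on $\Sigma$ so that the new $a_j$ lies in $\mathcal S$. Do this successively for all $j$. We obtain a formal solution $A+a(t)$ with coefficients in $\mathcal S$ and with $a_j|_{T\Sigma}=b_j|_{T\Sigma}$.

Near $F$, the bundle $\Orb$ is the graph of an analytic map from $\ker\pi$ to $\A^2$ that vanishes to second order. So the equation has the form
$$D\pi a=\mathcal N(a),$$
where $\mathcal N:W^{k+1,2}\to W^{k,2}$ is analytic and vanishes to second order at $0$. Let $\nu(x)=O(x^2)$ be a convergent majorant of $\mathcal N$, and put $b(t)=\sum\|b_j|_{T\Sigma}\|_{k+1/2}t^j$. By Lemma \ref{bdry} and induction, $\sum\|a_j\|_{k+1}t^j$ is majorized by the analytic solution of
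$$x=C\big(\nu(x)+b(t)\big),\qquad x(0)=0.$$
Hence the series converges for small $|t|$ to a solution $A'_t$ on $\Omega$.

It remains to glue $A'_t$ to $\bar A_t$. Put each of them in normal form along $\Sigma$: use the normal exponential map of its metric, and trivialize $\Q$ by parallel transport along the normal geodesics. The jets of the normal form along $\Sigma$ are analytic functions of finite jets of the connection. They are unchanged by automorphisms that are the identity over $\Sigma$. For $A'_t$ and $\bar A_t$ these jets are thus analytic in $t$ and have the same Taylor series. So they are equal, up to an order that tends to infinity with $k$.

Compose the two normalizing maps and cut off the result away from $\Sigma$. For large $k$ and small $|t|$ this gives automorphisms of $\Q|_\Omega$, equal to the identity at $t=0$, which carry $A'_t$ to a connection with the same $k_0$-jet as $\bar A_t$ along $\Sigma$. The two pieces then form the required family.\qed

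\section{A priori estimates}

Let $N$ be a filling of $H_{t_0}$, and let $A_t$ be a family through it given by Proposition \ref{open}. Dots denote derivatives at $t_0$. In this section, \emph{the constants depend only on the family of collars and on the quantities indicated. They do not depend on $t_0$ or on $N$.}

\subsection{The potential of the deformation}

Fix $c_2<c_1<c$ so that the levels $\rho=c,c_1,c_2$ are at distance at least $20$ from each other for all $t$. Let $\chi(\rho)$ be equal to $1$ for $\rho\leq c_2/2$ and to $0$ for $\rho\geq c_2$. Put $b=\partial_t\bar A_t$ and
$$\alpha=\pi(\dot A-\chi b).$$
Then $\alpha$ has compact support, and $D\alpha=-\pi(d\chi\wedge b)$ has bounded $L^2$ norm. Corollary \ref{L2} gives $\beta=\alpha-D\sigma$ with $\|\beta\|\leq C$. On $\Omega\cup\{\rho>c_2\}$ we have
\begin{equation}\label{beta}
D\beta=0,\qquad D^*\beta=0,\qquad\nabla^*\nabla\beta=(4-m)\beta,
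\end{equation}
and there $\dot g$ differs from $h(\beta)$ by a Lie derivative of $g$.

\begin{lm}\label{unit}
If $d(x,\Omega)\leq10$, then $\fint_{B_1(x)}(|\beta|^2+|\nabla\beta|^2)\leq C$.
\end{lm}

\begin{proof}
By the Caccioppoli inequality it suffices to bound $\int_{B_2(x)}|\beta|^2$ by $C\vol B_1(x)$. Let $\Omega'=\Omega\cup\{\rho\geq c_1\}$. The geometry is bounded near $\partial\Omega'$, so interior estimates give $|\beta|\leq C$ within distance $1$ of $\partial\Omega'$.

If $m\geq4$, then $|\beta|^2$ is subharmonic on $\Omega'$ by \eqref{beta}, and we are done by the maximum principle and volume comparison.

If $m=2$ or $3$, choose $\lambda>0$ with
$$(4m-1)(m+2)<4\lambda^2<4(6m-4).$$
This is possible because $28<32$ and $55<56$. Let $u=\psi e^{-\lambda d(x,\cdot)}$, where $\psi=\max(0,1-d(\cdot,\Omega'))$. By \eqref{beta} and Proposition \ref{weitz}(i),
$$5m\|u\beta\|^2\leq\|\nabla(u\beta)\|^2=\int|du|^2|\beta|^2+(4-m)\|u\beta\|^2 .$$
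It follows that
$$(6m-4-\lambda^2)\|u\beta\|^2\leq C\int_Ne^{-2\lambda d(x,\cdot)}.$$
By the Bishop--Gromov inequality, $\vol B_R(x)/\vol B_1(x)$ grows at an exponential rate at most $\sqrt{(4m-1)(m+2)}<2\lambda$. The last integral is thus at most $C\vol B_1(x)$.
\end{proof}

\subsection{Non-collapsing}

The form $\langle F\wedge F\rangle^m$ is a fixed nonzero multiple of the volume form. Its variation is the differential of $2m\langle\dot A\wedge F\rangle\wedge\langle F\wedge F\rangle^{m-1}$. By Stokes' theorem,
\begin{equation}\label{vol}
\Big|\frac{d}{dt}\vol\Omega\Big|\leq C_0 .
\end{equation}

Fix a smooth function $\psi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$V(y)=\int_N\psi(d(y,z))\,dz .$$
By volume comparison, $V(y)$ is comparable to $\vol B_R(y')$ whenever $d(y,y')\leq R$, with constants depending on $R\geq\frac12$. There is therefore $v_0>0$ such that $V\geq2v_0$ outside $\Omega$ for every filling.

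Let $\Psi\geq0$ be smooth, with $\Psi(s)=s^{-2}$ for $s\leq v_0/2$ and $\Psi(s)=0$ for $s\geq v_0$. We measure collapse by
$$\E=\int_N\Psi(V).$$

\begin{prop}\label{noncoll}
One has $V\geq C^{-1}(1+\E)^{-1}$ on $N$. If $\vol\Omega\leq w$, then $|\dot\E|\leq C_1(w)(1+\E)$.
\end{prop}

\begin{proof}
If $V(y)$ is small enough, then $\Psi(V)$ is comparable to $V(y)^{-2}$ on $B_1(y)$, whose volume is comparable to $V(y)$. This gives the first assertion.

The quantity $\E$ is invariant under diffeomorphisms. We may therefore compute $\dot\E$ as if $\dot g$ were equal to $h=h(\beta)$ within distance $10$ of $\Omega$. For almost every pair $(y,z)$ there is a unique minimizing geodesic $\gamma_{yz}$, and then $|\dot d(y,z)|\leq\frac12\int_{\gamma_{yz}}|h|$. By dominated convergence,
$$|\dot\E|\leq C\int\Psi(V)|h|+C\int|\Psi'(V(y))|\int_{B_1(y)}\Big(|h|(z)+\int_{\gamma_{yz}}|h|\Big)dz\,dy .$$
Cover $\{V\leq v_0\}\subset\Omega$ by balls $B_1(x_j)$ whose centres lie in this set and are $1$-separated. Put $V_j=V(x_j)$. On $B_1(x_j)$ we have $\Psi(V)\leq CV_j^{-2}$ and $|\Psi'(V)|\leq CV_j^{-3}$. Lemma \ref{unit} gives $\int_{B_4(x_j)}|h|\leq CV_j$. The segment inequality \cite[Theorem 2.11]{CC96} gives
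$$\int_{B_2(x_j)\times B_2(x_j)}\int_{\gamma_{yz}}|h|\leq CV_j\int_{B_4(x_j)}|h|\leq CV_j^2 .$$
So the points $y$ of $B_1(x_j)$ contribute at most $CV_j^{-1}\leq C\int_{B_{1/2}(x_j)}V^{-2}$. These smaller balls are disjoint, and $V^{-2}\leq\Psi(V)+4v_0^{-2}$. Summing over $j$ gives $|\dot\E|\leq C(\E+w+1)$.
\end{proof}

\subsection{Decay modulo gauge transformations}

For a section $\beta$ of $\A^1$ on $B_r=B_r(x)$, put
$$[\beta]_r=\inf_\sigma\Big(\fint_{B_r}|\beta-D\sigma|^2\Big)^{1/2},$$
where $\sigma$ runs over the smooth sections of $\Q$ on $B_r$.

The next estimate assumes no curvature bound. Its proof follows the scheme of Chiu's estimate for harmonic 1-forms \cite{Chi19}, by reduction to a frequency bound on cones. For harmonic 1-forms that scheme loses a small power of $r$, which we could not afford. The gain here comes from Proposition \ref{weitz}(iv).

\begin{prop}\label{decay}
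Let $N$ be any complete quaternionic-K\"ahler manifold with $\kappa=1$ and $\vol B_1(x)\geq v$. If $\beta\in L^2(B_1)$ and $D\beta=0$, then
$$[\beta]_r\leq C(m,v)\,r\,[\beta]_1\qquad(0<r\leq1).$$
\end{prop}

\begin{proof}
Let $\Theta(r)$ be the Bishop--Gromov volume ratio at $x$. Call $r$ \emph{good} if $r\leq\epsilon$ and $\Theta(8r)\geq(1-\epsilon)\Theta(4r)$. We claim that, for small $\epsilon=\epsilon(m,v)$,
\begin{equation}\label{half}
[\beta]_{r/2}\leq\tfrac12[\beta]_r\quad\text{if $r$ is good.}
\end{equation}
This suffices. Indeed, $\Theta$ is monotone and bounded below, so the number of dyadic scales that are not good is bounded in terms of $m$ and $v$. At those scales $[\beta]_{r/2}\leq C[\beta]_r$ by volume comparison.

\smallskip
\emph{Step 1: passage to a cone.}
Suppose that \eqref{half} fails along a sequence with $\epsilon\to0$. Rescale to $r=1$, so that $\kappa_j\to0$, and normalize $[\beta_j]_1=1$. Replace $\beta_j$ by its projection onto the orthogonal complement of the sections $D\sigma$ in $L^2(B_1)$. This does not change the seminorms. Then
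$$D\beta_j=0,\qquad D^*\beta_j=0,\qquad\fint_{B_1}|\beta_j|^2=1,\qquad\fint_{B_{1/2}}|\beta_j|^2\geq\tfrac14 .$$
By Proposition \ref{weitz}(iii), $\beta_j$ is smooth and $\nabla^*\nabla\beta_j=(4-m)\kappa_j\beta_j$. The mean value and Caccioppoli inequalities bound $\sup|\beta_j|$ and $\int|\nabla\beta_j|^2$ on each $B_s$, $s<1$.

We use the following facts about non-collapsed limits of Einstein manifolds \cite{And90,CC96,CC97,CN15}. A subsequence converges in the Gromov--Hausdorff sense, and volumes converge. Because the scales are good, the limit ball $B_2$ is the ball about the vertex in a metric cone $C(Y)$. The convergence is smooth outside a closed singular set of Hausdorff codimension at least $4$. Let $\mathcal R$ be the complement of this set and of the vertex. There are cut-off functions supported in $\mathcal R$ which tend to $1$ almost everywhere and whose gradients tend to $0$ in $L^2$.

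On $\mathcal R$ the metric is a Ricci-flat cone, and the parallel bundles $\Q_j$ subconverge to a flat bundle $\Q$. The $\beta_j$ subconverge smoothly on $\mathcal R\cap B_1$ to a section $\beta$ with
$$\nabla^*\nabla\beta=0,\quad D\beta=0,\quad\delta\beta=0,\quad\fint_{B_1}|\beta|^2\leq1,\quad\fint_{B_{1/2}}|\beta|^2\geq\tfrac14 .$$
On each $B_s$, $s<1$, the section $\beta$ is bounded and $\nabla\beta\in L^2$.

The cut-off functions have two consequences. First, the divergence theorem holds on $B_r$, for almost every $r$, for vector fields in $L^2$ with divergence in $L^1$. Second,
\begin{equation}\label{orth}
\int_{B_1}\langle\beta,\nabla f\rangle=0
\end{equation}
for every section $f$ of $\Q$ which is bounded and has $L^2$ gradient on a ball $B_{1+\eta}$. Indeed, if $f$ has compact support in $\mathcal R$, we transplant it to the approximating manifolds and use the orthogonality of $\beta_j$. The general case follows by cutting off.

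\smallskip
\emph{Step 2: $\beta$ has no radial component.}
Put $\sigma=\beta(r\partial_r)$. Since $\nabla(r\partial_r)=\mathrm{Id}$ and $\delta\beta=0$, the section $\sigma$ is harmonic. Trivialize $\Q$ along the rays by parallel transport. The dilates $\sigma_s(y)=\sigma(sy)$ are then harmonic as well. For $a,b\in(0,1)$ put
$$G(a,b)=\int_Y\langle\sigma(ay),\sigma(by)\rangle\,dy .$$
This function is continuous and locally in $W^{1,1}$. Green's identity for two dilates of $\sigma$ gives $(a\partial_a-b\partial_b)G=0$. So $G$ depends only on $ab$.

Apply \eqref{orth} to $f=\sigma_s$, with $0<s<1$. As $\delta\beta=0$, we obtain
$$0=\lim_{r\to1}r^{4m-2}G(r,sr)=\lim_{r\to1}G(\sqrt s\,r,\sqrt s\,r)=\int_Y|\sigma(\sqrt s\,y)|^2dy .$$
Hence $\sigma=0$.

\smallskip
\emph{Step 3: the frequency bound.}
Consider the vector field $W=\sum_{a,b}\langle\beta(e_a),(\nabla_{e_a}\beta)(e_b)\rangle e_b$. Its divergence is $\langle\nabla\beta,\sw\nabla\beta\rangle$, because $\delta\beta=0$, the metric is Ricci-flat and $\Q$ is flat. Differentiating $\beta(r\partial_r)=0$ gives $\langle W,\partial_r\rangle=-|\beta|^2/r$. By Proposition \ref{weitz}(iv) and the harmonicity of $\beta$, for almost every $r$,
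$$\frac1r\int_{\partial B_r}|\beta|^2=-\int_{B_r}\langle\nabla\beta,\sw\nabla\beta\rangle\leq\frac13\int_{B_r}|\nabla\beta|^2=\frac16\int_{\partial B_r}\partial_r|\beta|^2 .$$
Thus $r^{-6}\fint_{\partial B_r}|\beta|^2$ is nondecreasing, and $\fint_{B_{1/2}}|\beta|^2\leq2^{-6}$. This contradicts Step 1.
\end{proof}

\subsection{The curvature}

We return to the family $A_t$. Let $K_*\geq1$ exceed the norm of the curvature on all the collars $\{\rho\leq c\}$, and put
$$K=\max\big(K_*,\max_\Omega|\Rm|\big).$$

\begin{prop}\label{curvature}
If $V\geq v$ on $N$, then the upper right derivative of $K$ at $t_0$ is at most $C_2(v)K$.
\end{prop}

\begin{proof}
It suffices to bound $\partial_t|\Rm|$ at each point $x$ where $|\Rm|(x)=K$. Such a point lies in the interior of $\Omega$ and is critical for $|\Rm|$. So $\partial_t|\Rm|(x)$ is unchanged when a Lie derivative of $g$ is added to $\dot g$.

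Put $r=K^{-1/2}$. By Lemma \ref{unit} and Proposition \ref{decay}, there is a section $\beta'=\beta-D\sigma$ on $B_r(x)$ with $\fint|\beta'|^2\leq Cr^2$. Minimize further over $\sigma\in W^{1,2}_0(B_r)$, which is possible by Proposition \ref{weitz}(i). We may then assume that $D^*\beta'=0$, so that $\beta'$ satisfies \eqref{beta}.

At scale $r$ the Einstein metric $g$ has bounded curvature and is non-collapsed. Interior estimates give $|\nabla^j\beta'|(x)\leq Cr^{1-j}$ for $j\leq3$. Near $x$, the tensor $h'=h(\beta')$ differs from $\dot g$ by a Lie derivative. Therefore
$$\big|\partial_t|\Rm|(x)\big|\leq C\big(|\nabla^2h'|+K|h'|\big)(x)\leq CK.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\Omega_0$, $\E_0$ and $K_0$ refer to the given filling of $H_0$. We choose constants in the following order:
\begin{itemize}
\item $w=\vol\Omega_0+C_0+1$, with $C_0$ as in \eqref{vol};
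\item $C_1=C_1(w)$, as in Proposition \ref{noncoll};
\item $v$, the lower bound for $V$ given by that proposition when $1+\E\leq(1+\E_0)e^{C_1+1}$;
\item $C_2=C_2(v)$, as in Proposition \ref{curvature}.
\end{itemize}
Let $\mathcal I$ be the set of $t\in[0,1]$ such that $H_t$ has a filling, diffeomorphic to $N$, which satisfies
\begin{gather*}
\vol\Omega\leq\vol\Omega_0+(C_0+1)t,\\
1+\E\leq(1+\E_0)e^{(C_1+1)t},\qquad K\leq K_0e^{(C_2+1)t}.
\end{gather*}
It contains $0$. If $t_0\in\mathcal I$ and $t_0<1$, Proposition \ref{open} gives fillings for $t$ near $t_0$. By \eqref{vol} and Propositions \ref{noncoll} and \ref{curvature}, they satisfy the three inequalities for $t$ slightly larger than $t_0$. It remains to show that $\mathcal I$ is closed.

Let $t_j\in\mathcal I$ tend to $t$, with fillings $N_j$. Their curvatures are uniformly bounded, and their unit balls have volume at least $v$. The volume of the unit neighbourhood of $\Omega_j$ is bounded, so the diameter of $\Omega_j$ is bounded too. Take base points on $\Sigma$. By the Cheeger--Gromov theorem and the regularity of Einstein metrics, a subsequence converges smoothly to a complete quaternionic-K\"ahler manifold $N_\infty$.

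The embeddings of the collars converge to an isometric immersion $\iota$ of the collar $M\times(0,c]$ of $H_t$. It is injective on $M\times(0,c)$, as a limit of isometric embeddings of manifolds of the same dimension. Suppose that two points of $M\times(0,c]$ had the same image. They would both lie on $\Sigma$, and near their image we would have two strictly convex hypersurfaces through one point with disjoint exteriors. This is impossible: in normal coordinates each exterior contains a punctured neighbourhood of the point in the tangent hyperplane, and the two hyperplanes have a line in common.

So $\iota$ is an embedding. The complement of $\iota(M\times(0,c))$ is a compact domain, the smooth limit of the $\Omega_j$. Thus $N_\infty$ is a filling of $H_t$, diffeomorphic to $N_j$ for large $j$. The three inequalities pass to the limit, so $t\in\mathcal I$. Hence $\mathcal I=[0,1]$.\qed

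\section{Final remarks}

Analyticity of the boundary data is used to construct the collars and to continue a filling for a short time. The estimates of Section 5 hold for any differentiable family of complete quaternionic-K\"ahler metrics whose ends satisfy the uniform bounds used there. We have not treated paths of structures that are only smooth, so Theorem \ref{main} does not contain the theorem of \cite{Biq02} for non-analytic data.

Two questions are left open. The first is whether every analytic QC structure on the sphere can be joined to the standard one. The second is whether every closed analytic QC manifold has a filling once singular points and cusps are allowed. Theorem \ref{main} shows that singularities and cusps cannot be created by an analytic deformation of the boundary of a smooth filling.

\end{document}
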